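\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Global well-posedness and scattering for the conformal wave equation at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the defocusing cubic wave equation in three dimensions, and the defocusing quintic wave equation in two dimensions, are globally well-posed and scattering for all data in $\dot H^{1/2}\times\dot H^{-1/2}$, with no symmetry assumption. In dimensions $d\ge4$ we extend Dodson's theorem on the radial conformal equation to all radial data whose free evolution has finite Strichartz norm. This condition is also necessary.
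\end{abstract}

\section{Introduction}
We study the defocusing conformal wave equation for $u:\R\times\R^d\to\R$,
\begin{equation}\label{nlw}
u_{tt}-\Delta u+f(u)=0,\qquad f(u)=|u|^{\frac4{d-1}}u,\qquad (u,u_t)|_{t=0}=(u_0,u_1).
\end{equation}
Throughout,
\[
p=\frac{d+3}{d-1},\qquad q=p+1,\qquad \theta=\frac2{d+1},\qquad\text{so that}\qquad \frac1q=\frac{1-\theta}2,\qquad p-1=\theta q .
\]
We write $\|\cdot\|_r$ for the norm of $L^r(\R^{1+d})$, and $\cH$ for the Hilbert space of free waves with data in $\dot H^{1/2}\times\dot H^{-1/2}$.

Dodson proved global well-posedness and scattering for \emph{radial} data in $\dot H^{1/2}\times\dot H^{-1/2}$, for $d=3$ in \cite{D1} and for $d\ge4$ in \cite{D3}. Our first theorem removes the symmetry assumption in low dimensions.

\begin{theorem}\label{t1}
Let $d=2$ or $d=3$. Then \eqref{nlw} is globally well-posed and scattering for every $(u_0,u_1)\in\dot H^{1/2}\times\dot H^{-1/2}$, and
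\[
\|u\|_q\le C\big(\|u_0\|_{\dot H^{1/2}}+\|u_1\|_{\dot H^{-1/2}}\big)
\]
for some function $C:[0,\infty)\to[0,\infty)$.
\end{theorem}

Our second theorem contains the main theorem of \cite{D3} and replaces its hypothesis by the weakest possible one for radial data.

\begin{theorem}\label{t2}
Let $d\ge4$, and let $(u_0,u_1)$ be radial data whose free evolution $\phi$ lies in $L^q(\R^{1+d})$. Then \eqref{nlw} is globally well-posed and scattering, and $\|u\|_q\le C(d,\|\phi\|_q)$.
\end{theorem}

\begin{definition}
Let $\phi$ be the free evolution of the data. A solution is a function which lies in $L^q(I\times\R^d)$ for bounded intervals $I$ and satisfies
\[
u(t)=\phi(t)-\int_0^t\frac{\sin((t-\tau)\sqrt{-\Delta})}{\sqrt{-\Delta}}f(u(\tau))\,d\tau .
\]
Global well-posedness means that there is exactly one solution on $\R$, and that it depends continuously on $\phi$. The solution scatters if there are $\psi^\pm\in\cH$ such that the Cauchy data of $u-\phi-\psi^\pm$ tend to zero in $\dot H^{1/2}\times\dot H^{-1/2}$ as $t\to\pm\infty$.
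\end{definition}

The space in Theorem \ref{t1} is scale invariant, and well-posedness fails at lower Sobolev regularity \cite{LS,CCT}. The hypothesis of Theorem \ref{t2} is necessary, because $u\in L^q$ implies $\phi\in L^q$ by the Strichartz estimate. It is strictly weaker than $\phi\in\cH$: take a sum of widely spaced time translates of one wave, with coefficients in $\ell^q\setminus\ell^2$.

\begin{remark}
We do not prove Theorem \ref{t1} for $d\ge4$. Its proof uses that $f$ is a polynomial and that $\theta\ge\frac12$, and the nonradial problem in higher dimensions remains open. The functions $C$ are not explicit.
\end{remark}

\subsection{Outline of previous results}
The local and small data theory is due to Lindblad and Sogge \cite{LS}. Strauss \cite{Sta} obtained scattering for regular, decaying data from the conformal energy.

For the cubic equation without symmetry, global well-posedness in $H^s\times H^{s-1}$ was proved for $s>\frac34$ in \cite{KPV} (see also \cite{GP,BC}) and for $s>\frac{13}{18}$ in \cite{Ro}. The range $s>\frac12$ was recently proposed as a problem by Su and Zhao \cite{SZ}. Global existence for nonradial data in a smaller critical Besov space is studied in \cite{D2}. Scattering of nonradial solutions which are assumed to stay bounded in the critical space was proved in \cite{DLMM} for powers strictly between $3$ and $5$. That paper leaves out the cubic case, in part because $\cH$ is Lorentz invariant. For $d=2$, scattering for smooth, decaying, radial data is proved in \cite{SS}.

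\subsection{Outline of the argument}
As in the Fourier truncation method \cite{Bo,KPV} and the $I$-method \cite{CKSTT}, we show that a conserved quantity, truncated in frequency, is almost conserved. We use the momentum in one null direction, and we truncate only in that direction. This momentum bounds the flux of $|u|^q$ through every light cone. There are three further ingredients.

First, if the flux is much smaller than $K$, then the potential $|u|^{p-1}$ is a small perturbation at frequencies above $K$, for all time (Lemma \ref{weighted}). The proof uses the analytic family of \cite{Ri,Str}. Related weighted estimates appear in \cite{RV,CIW}, and \cite{SZ} controls high-low interactions for the Schr\"odinger equation by the low frequency energy.

Second, the large part of the solution is essentially analytic in the null direction. At frequency $\Lambda K$ it has size $K^Ce^{-\Lambda}$, which is negligible once $\Lambda\gg\log K$. We prove this with exponential weights, in the spirit of \cite{FT}, and a Strichartz estimate in flux norms (Lemma \ref{logS}). That estimate loses a logarithm, like the inequality of \cite{BrG}.

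Third, the factor $\log K$ costs nothing. The squared norms of the dyadic pieces of $\phi$ are summable, so they are $o(1/\log K)$ along a sequence of frequencies $K$.

For Theorem \ref{t2} we use Dodson's idea \cite{D3} of dividing the nonlinearity according to the size of $u$. Our observation is that the Morawetz estimate then closes with nothing more than an $L^q$ bound on the small part.

Section 2 contains the local theory and Section 3 the flux estimates. Existence is proved in Section 4 for $d=2,3$ and in Section 5 for $d\ge4$. Section 6 gives the uniform bounds.

\section{Strichartz estimates and small data results}
Let $R$ and $R^*$ be the retarded and advanced inverses of $\Box=\partial_t^2-\Delta$, and let $E=R-R^*$. The estimates of \cite{Str} are
\begin{equation}\label{str}
\|\phi\|_q\lesssim\|\phi\|_{\cH},\qquad \|RF\|_q+\|R^*F\|_q+\|EF\|_{\cH}\lesssim\|F\|_{q'} .
\end{equation}
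Moreover $(RF,\partial_tRF)$ is bounded and continuous in $\dot H^{1/2}\times\dot H^{-1/2}$.

Let $C^\pm=\{\pm t>|x|\}$. A \emph{future set} is an open set $\Omega$ with $\Omega+C^+\subset\Omega$. It is empty, or all of $\R^{1+d}$, or the region above a $1$-Lipschitz graph. A \emph{past set} is the complement of a future set, and we ignore boundaries. For $0\le a\le1$ and $\Phi\in L^q$, consider
\begin{equation}\label{eq}
u+R(af(u))=\Phi .
\end{equation}
A solution on a past set $D$ is a function $u\in L^q(D)$ satisfying \eqref{eq} on $D$.

\begin{lemma}\label{local}
There is $\epsilon_0>0$ such that the following hold.

(a) Solutions on $D$ are unique. If the norm of $\Phi$ in $L^q(D\cap\{a\ne0\})$ is at most $\epsilon_0$, then a solution on $D$ exists, and its norm in that space is at most twice that of $\Phi$.

(b) Suppose $\Phi$ has a global solution with $\|u\|_q\le B$. If $\|\Phi'-\Phi\|_q\le\epsilon(B)$, then $\Phi'$ has a global solution $u'$, and $\|u'-u\|_q\le C(B)\|\Phi'-\Phi\|_q$.
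\end{lemma}
\begin{proof}
Existence in (a) is the contraction argument based on \eqref{str} and $|f(u)-f(u')|\lesssim(|u|+|u'|)^{p-1}|u-u'|$. For uniqueness and (b), apply the same argument successively on finitely many time intervals on which the given solutions are small.
\end{proof}

If $u$ solves \eqref{eq} on $D$, then continuing $u$ to $D^c$ amounts to solving \eqref{eq} with $a$ replaced by $1_{D^c}a$ and $\Phi$ replaced by $\Phi-E(1_Daf(u))$. This is because $E=R$ on $D^c$ for sources in $D$. We call this \emph{restarting}. Also, if $\Omega$ is a future set, the problem with $(a,\Phi)=(1_\Omega,\Phi)$ is equivalent to the problem with $(1,1_\Omega\Phi)$, whose solution vanishes off $\Omega$.

\begin{theorem}\label{t3}
The equation $u+Rf(u)=\Phi$ has a solution $u\in L^q(\R^{1+d})$ in each of these cases.

(i) $d\in\{2,3\}$ and $\Phi=1_\Omega\phi$, with $\phi\in\cH$ and $\Omega$ a future set. Then $\|u\|_q\le C(\|\phi\|_{\cH})$.

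(ii) $d\ge4$ and $\Phi\in L^q$ is any function which is radial in $x$. Then $\|u\|_q\le C(d,\|\Phi\|_q)$.
\end{theorem}

Theorems \ref{t1} and \ref{t2} follow by taking $\Phi=1_{t>0}\phi$, using Lemma \ref{local}, and reversing time. Scattering holds with $\psi^+=-E(1_{t>0}f(u))$.

\section{Flux estimates on light cones}
In this section and the next, $d\in\{2,3\}$. We use coordinates $z=(\sigma,s,y)$, with
\[
\sigma=\tfrac12(t-x_d),\qquad s=\tfrac12(t+x_d),\qquad y=(x_1,\dots,x_{d-1}),
\]
and the measure $d\sigma\,ds\,dy$. The dual variables are $(\xi,k,\eta)$. Then $\Box=\partial_\sigma\partial_s-\Delta_y$. Free waves evolve in $\sigma$ by the unitary group $e^{\sigma\partial_s^{-1}\Delta_y}$ on $L^2_{s,y}$, and
\begin{equation}\label{front}
\partial_sRF(\sigma)=\int_{-\infty}^\sigma e^{(\sigma-\sigma')\partial_s^{-1}\Delta_y}F(\sigma')\,d\sigma'\qquad\text{for }F\in L^1_\sigma L^2_{s,y}\cap L^{q'}.
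\end{equation}
For a free wave, $\|\phi\|_{\cH}$ is a constant multiple of $\||D_s|^{1/2}\phi(\sigma)\|_{L^2_{s,y}}$. The null momentum is $\cP(\phi)^2$, where
\begin{equation}\label{mom}
\cP(\phi)=\|\partial_s\phi(\sigma)\|_{L^2_{s,y}}=\|\nabla_y\phi(s)\|_{L^2_{\sigma,y}} .
\end{equation}
These norms do not depend on $\sigma$ or $s$. They agree by Plancherel's theorem and the change of variables $\xi=|\eta|^2/k$.

The \emph{spectrum} of a function is its Fourier support in $k$. Let $P_{\le M}$ be a smooth even multiplier in $k/M$, equal to $1$ for $|k|\le M$ and to $0$ for $|k|\ge2M$, and let $P_{>M}=1-P_{\le M}$. Let $\Pi_j$, $j\in\mathbb Z$, be a partition of unity by translates of one smooth multiplier, supported in $[j-1,j+1]$. These operators are uniformly bounded in every norm below, since each norm is invariant under translation in $s$.

Fix a Schwartz function $\rho\ge0$ with integral $1$ and spectrum in $[-1,1]$, which is positive on $[-1,1]$. For a past set $D$, let $\chi_D$ be the convolution of $1_D$ with $\rho$ in $s$. Then $\partial_s\chi_D\le0$.

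Put $\Gamma(z)=s-|y|^2/4\sigma$, so that $\Gamma(z-z_0)=0$ is the light cone with vertex $z_0$. A \emph{slab of width $\ell$} is a set $\{|\Gamma(z-z_0)|\le\ell\}$, and its \emph{backward half} is the part where $\sigma<\sigma_0$. Define
\[
\|h\|_X=\sup_\Sigma\|h\|_{L^q(\Sigma)},\qquad \|F\|_Y=\sup_\Sigma\|F\|_{L^{q'}(\Sigma)},
\]
with $\Sigma$ ranging over slabs of width $1$. Define $X_-$ and $Y_-$ using only the backward halves. Letting $\sigma_0\to+\infty$ shows that all these norms control the corresponding norms on the sets $\{|s-s_0|\le1\}$.

The map $\tilde z=(-1/\sigma,\Gamma(z),y/\sigma)$ satisfies
\[
\Gamma(\tilde z-\tilde z')=\Gamma(z-z'),\qquad \tilde\sigma-\tilde\sigma'=(\sigma-\sigma')/\sigma\sigma' .
\]
On either half-space $\pm\sigma>0$, set
\begin{equation}\label{lens}
\tilde u(\tilde z)=|\sigma|^{\frac{d-1}2}u(z),\qquad \tilde F(\tilde z)=|\sigma|^{\frac{d+3}2}F(z).
\end{equation}
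For each fixed $k$ this is the pseudoconformal symmetry of the Schr\"odinger equation. It preserves the causal order, the norms of $L^q$ and $L^{q'}$ and their slab versions, and it commutes with $R$, $R^*$, $f$ and translation in $s$. It takes a free wave to the restriction of a free wave with the same $\cH$ norm and the same $\cP$.

We use the Riesz family $R_\zeta$, $0\le\operatorname{Re}\zeta\le1/\theta$, for which $R_1=R$ \cite{Ri}. Its symbol is $(|\eta|^2-\xi k)^{-\zeta}$, where the argument of $|\eta|^2-\xi k$ is taken to be $\pi\operatorname{sgn}k$ when it is negative. Its kernel is
\[
c(\zeta)\,1_{\sigma>0}\,(4\sigma\Gamma)_+^{\zeta-1/\theta},\qquad |c(\zeta)|\lesssim e^{C|\operatorname{Im}\zeta|}.
\]
Factors $e^{C|\operatorname{Im}\zeta|}$ are harmless in Stein's interpolation theorem, and we suppress them.

\begin{lemma}\label{weighted}
Let $W\ge0$ and $M>0$, and suppose that $\int_\Sigma W^{1/\theta}\le1$ for every slab $\Sigma$ of width $1/M$. Then
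\[
\|W^{1/2}P_{>M}R(W^{1/2}g)\|_2\lesssim\|g\|_2,\qquad \|W^{1/2}P_{>M}\phi\|_2\lesssim\|\phi\|_{\cH}.
\]
The first estimate also holds for $R^*$.
\end{lemma}
\begin{proof}
The boost $(\sigma,s)\mapsto(\sigma/M,Ms)$ reduces us to $M=1$. Let $m$ be smooth, with $m=0$ for $k\le1$ and $m=1$ for $k\ge2$, and consider
\[
(\zeta-1/\theta)\,W^{\zeta/2}\,m(D_s)R_\zeta\,W^{\zeta/2}.
\]
This is bounded on $L^2$ when $\operatorname{Re}\zeta=0$. When $\zeta=1/\theta+i\gamma$, the kernel of $\gamma\,m(D_s)R_\zeta$ is bounded by
\[
\Big|\gamma\int e^{ik\Gamma}m(k)k^{-1-i\gamma}\,dk\Big|\lesssim\langle\gamma\rangle^3\langle\Gamma\rangle^{-2}.
\]
To see this for $|\Gamma|\ge1$, integrate by parts twice. For $|\Gamma|\le1$, split at $k=1/|\Gamma|$ and use $|\gamma\int_1^Ak^{-1-i\gamma}dk|\le2$.

By hypothesis $\int\langle\Gamma(z-z')\rangle^{-2}W^{1/\theta}(z')\,dz'\lesssim1$ for all $z$, and $\Gamma$ is odd. Schur's test with the function $W^{1/2\theta}$ therefore gives $L^2$ boundedness on this line. By interpolation, $W^{1/2}m(D_s)RW^{1/2}$ is bounded on $L^2$. The same holds for $m(-D_s)$ and, by duality, for $R^*$.

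This proves the first estimate. The second follows by the $TT^*$ argument, since here $TT^*$ is a constant multiple of $W^{1/2}P_{>1}^2\operatorname{sgn}(D_s)EW^{1/2}$.
\end{proof}

Define
\[
\|w\|_{\cS}=\sup_{\|h\|_X\le1}\big\||h|^{\frac{p-1}2}w\big\|_2,\qquad \|G\|_{\cN}=\sup_{\|w\|_{\cS}\le1}\int|Gw| .
\]
Taking $h$ proportional to $w$, and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{basic}
\|w\|_X\le\|w\|_q\le\|w\|_{\cS},\qquad \|G\|_{\cN}\le\|G\|_{q'},\qquad \big\||h|^{p-1}w\big\|_{\cN}\le\|h\|_X^{p-1}\|w\|_{\cS}.
\end{equation}
Lemma \ref{weighted} with $W=|h_1|^{p-1}+|h_2|^{p-1}$, together with duality, gives
\begin{equation}\label{SN}
\|P_{>1}(\phi+RG)\|_{\cS}+\|P_{>1}EG\|_{\cH}\lesssim\|\phi\|_{\cH}+\|G\|_{\cN}.
\end{equation}
Suppose now that $h$ has spectrum in $[-M_0,M_0]$ and that $M,M_0\ge1$. Bernstein's inequality in $s$ bounds the integral of $|h|^q$ over a slab of width $1/M$ by $C(M_0/M)\|h\|_X^q$. Taking $h_1=(M/M_0)^{1/q}h/\|h\|_X$ in the same argument, we obtain
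\begin{equation}\label{gain}
\int|h|^{p-1}|P_{>M}(\phi+RG)|^2\lesssim(M_0/M)^\theta\|h\|_X^{p-1}\big(\|\phi\|_{\cH}+\|G\|_{\cN}\big)^2 .
\end{equation}

The next estimate has flux norms on both sides.

\begin{lemma}\label{logS}
There are absolute constants $c,C>0$ with the following property. Let $|j|\ge4$ and $L\ge2$, let $F\in L^{q'}$ have spectrum in $[j-1,j+1]$, and put $\cE=\sup_D\cP(E(\chi_DF))$, the supremum being over past sets. Then
\[
\|RF\|_{X_-}\lesssim|j|^{-\theta}(\log L)^{1-\theta}\|F\|_{Y_-}+|j|^CL^{-c}\big(\|F\|_Y+\cE\big).
\]
\end{lemma}
\begin{proof}
Take a backward half slab with vertex at the origin. We may discard the part of $F$ in $\sigma>0$ and apply \eqref{lens}. The half slab is mapped into $\Sigma=\{|s|\le1\}$, and the backward cone $\{\sigma<0,\ \Gamma<-L\}$ is mapped to $\{\sigma>0,\ s<-L\}$. So it suffices to estimate $RF$ in $L^q(\Sigma)$, knowing that $\cP(E(\chi_-F))\le\cE$, where $\chi_-=\chi_{\{s<-L\}}$.

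Let $\chi_+=1-\chi_{\{s<L\}}$ and $\chi_0=1-\chi_--\chi_+$. Then
\[
RF=R(\chi_0F)+E(\chi_-F)+R^*(\chi_-F)+R(\chi_+F).
\]
On $\Sigma$, the last two terms depend only on $1_{s\ge-1}\chi_-F$ and $1_{s\le1}\chi_+F$. By \eqref{str} they are $O(L^{-1}\|F\|_Y)$. For the first two terms, let $m_j(k)=m_0(k-j)$ be a smooth cutoff, equal to $1$ on $[j-2,j+2]$ and supported in $[j-3,j+3]$. It acts as the identity on $\chi_0F$ and $\chi_-F$.

\emph{The near part.} When $\operatorname{Re}\zeta=1/\theta$, the kernel of $m_j(D_s)R_\zeta$ is $O(|j|^{-1}1_{\sigma>0}\langle\Gamma\rangle^{-2})$. Hence
\[
\|m_j(D_s)R_\zeta G\|_\infty\lesssim|j|^{-1}\sup_{\Sigma'}\|G\|_{L^1(\Sigma')},
\]
with $\Sigma'$ ranging over backward half slabs of width $1$.

When $\zeta=i\gamma$, fix $(\xi,\eta)$ and let $k_0=|\eta|^2/\xi$. On each side of $k_0$ the symbol is a bounded multiple of $m_j(k)|k-k_0|^{-i\gamma}$. Its inverse Fourier transform in $k$ is $O(\langle s\rangle^{-1})$, uniformly in $k_0$: remove the set $|k-k_0|\le1/|s|$ and integrate by parts twice. Plancherel's theorem in $(\sigma,y)$ gives
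\[
\|m_j(D_s)R_{i\gamma}G\|_{L^2(\Sigma)}\lesssim\sum_{n\in\mathbb Z}\langle n\rangle^{-1}\|G\|_{L^2(|s-n|\le1)} .
\]
Apply these bounds to $G_\zeta=\operatorname{sgn}(\chi_0F)\,|\chi_0F|^{q'(1+\theta\zeta)/2}$. The first is $\lesssim|j|^{-1}\|F\|_{Y_-}^{q'}$. The second is $\lesssim\log L\,\|F\|_{Y_-}^{q'/2}$, because $\chi_0$ decays rapidly outside $[-L,L]$. Since $G_1=\chi_0F$, interpolation yields
\[
\|R(\chi_0F)\|_{L^q(\Sigma)}\lesssim|j|^{-\theta}(\log L)^{1-\theta}\|F\|_{Y_-}.
\]

\emph{The far part.} Let $\psi=E(\chi_-F)$, and let $\psi_\lambda$ be its Littlewood--Paley pieces in $y$. Put $\epsilon=1/(2q)$. We claim that on $\Sigma$
\begin{equation}\label{far}
|\psi_\lambda|\lesssim\lambda^{\frac{d-1}2}B,\qquad B=|j|^CL^{-\epsilon}\|F\|_Y .
\end{equation}
By scaling in $(\sigma,y)$ we may take $\lambda=1$. Then $\psi_1=\omega*(\chi_-F)$, where
\[
\omega(z)=\iint e^{i(ks+\eta\cdot y+\sigma|\eta|^2/k)}k^{-1}m_j(k)\beta(\eta)\,dk\,d\eta
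\]
for a fixed $\beta\in C_c^\infty$. For $|\sigma|\le1$, $\omega$ decays rapidly in $(s,y)$. For $|\sigma|\ge1$, use the Schr\"odinger kernel to write the $\eta$ integral as a constant times
\[
|k/\sigma|^{\frac{d-1}2}\int e^{-ik|y-y'|^2/4\sigma}\check\beta(y')\,dy' .
\]
Factoring out $e^{-ik|y|^2/4\sigma}$ and integrating by parts in $y'$ and $k$, we find
\[
|\omega|\lesssim|j|^C|\sigma|^{-\frac{d-1}2}\langle\Gamma\rangle^{-3}\langle y/\sigma\rangle^{-10}.
\]
In this region $\langle s\rangle\lesssim\langle\Gamma\rangle|\sigma|\langle y/\sigma\rangle^2$. Therefore
\[
\int_{|\sigma|\ge1,\ |\Gamma-n|\le1}\big(\langle s\rangle^\epsilon|\omega|\big)^q\lesssim|j|^{Cq}\langle n\rangle^{-2q}\int_1^\infty\sigma^{-3/2}\,d\sigma .
\]
Now use $\chi_-\lesssim L^{-\epsilon}\langle s\rangle^\epsilon$ and H\"older's inequality on each slab. For the region $|\sigma|\le1$, use the sets $|s-n|\le1$ instead. Summing in $n$ proves \eqref{far}.

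We finish as in the refined Sobolev inequality \cite{GMO}. Let $g^2=\sum_\lambda\lambda^2|\psi_\lambda|^2$. By \eqref{mom}, $\|g\|_{L^2(\Sigma)}\lesssim\cE$. On $\Sigma$,
\[
|\psi|\lesssim\sum_\lambda\min\big(\lambda^{\frac{d-1}2}B,\ \lambda^{-1}g\big)\lesssim B^\theta g^{1-\theta}.
\]
Since $q(1-\theta)=2$, we get $\|\psi\|_{L^q(\Sigma)}\lesssim B^\theta\cE^{1-\theta}$, which completes the proof.
\end{proof}

Finally, we record the conservation law.

\begin{lemma}\label{energy}
Let $\phi\in\cH$ and $F\in L^{q'}$ have bounded spectrum, and let $v=\phi+RF$. For every past set $D$,
\[
\cP\big(\phi+E(\chi_DF)\big)^2\le\cP(\phi)^2+2\int\chi_DF\,\partial_sv .
\]
\end{lemma}
\begin{proof}
Suppose first that $F\in L^1_\sigma L^2_{s,y}$. The function $v_D=\phi+R(1_DF)$ equals $v$ on $D$. By \eqref{front},
\[
\frac d{d\sigma}\|\partial_sv_D\|_{L^2_{s,y}}^2=2\int1_DF\,\partial_sv\,ds\,dy .
\]
Integrating in $\sigma$ gives the assertion with $1_D$ in place of $\chi_D$. Average over the translates of $D$ in $s$, using the convexity of $\cP^2$.

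In general, restrict $F$ to the set of $(\sigma,y)$ where $|(\sigma,y)|+\|F\|_{L^{q'}_s}\le n$. By Bernstein's inequality the first case applies, and we let $n\to\infty$ using \eqref{str}.
\end{proof}

\section{Scattering when $d=2,3$}
Here $f(u)=u^p$ with $p\in\{3,5\}$. We first solve the equation with the nonlinearity switched on and off smoothly.

\begin{proposition}\label{main}
Let $\phi\in\cH$. Let $0\le b\le1$ be measurable, supported in a bounded range of $s$, and smooth in $s$ with each $\partial_s^mb$ bounded. Suppose that a past set $D_0$ contains $\{\partial_sb>0\}$ and that $\|\phi\|_{L^q(D_0\cap\{b\ne0\})}\le\epsilon_0$. Then the equation $u=\phi-Rf(bu)$ has a solution in $L^q(\R^{1+d})$.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of scale.} After a boost, $b$ is supported in $|s|\le1$. Let $\mu$ be the finite measure which distributes $\|\phi\|_{\cH}^2$ according to $\log|k|$. For large $K=e^x$, put
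\[
\Lambda=\lceil20\log K\rceil,\qquad N=3p\Lambda,\qquad I_x=[x-100\log\Lambda,\ x+100\log\Lambda].
\]
By Fubini's theorem, $\int^\infty\mu(I_x)\,dx/\log x<\infty$. Since $\int^\infty dx/(x\log x)=\infty$, there is a sequence $K\to\infty$ along which $\Lambda\mu(I_x)\to0$.

Take $K$ in this sequence and apply the boost $(\sigma,s)\mapsto(\sigma/K,Ks)$. Now $b$ is supported in $|s|\le K$ and $\partial_s^mb=O(K^{-m})$. With $Q=P_{>4}$,
\begin{equation}\label{data}
\|Q\phi\|_{\cH}=o(1),\qquad \|P_{\le\Lambda^{99}}Q\phi\|_{\cH}=o(\Lambda^{-1/2}),\qquad \cP(P_{\le N}\phi)=o(1).
\end{equation}
The last bound holds because $\cP(P_{\le N}\phi)^2\lesssim N\mu(I_x)+\Lambda^{-100}\|\phi\|_{\cH}^2$.

Let $\delta>0$ be a small absolute constant. Suppose that for every $\lambda\in[0,\lambda_0]$, where $\lambda_0\le1$, the equation with free wave $\lambda\phi$ has a solution $u\in L^q$ satisfying
\begin{equation}\label{boot}
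\|bu\|_X\le\delta,\qquad \sup_D\cP\big(E(\chi_DP_{\le N}f(bu))\big)\le1 .
\end{equation}
We will show that both left sides are $o(1)$ as $K\to\infty$. From now on we write $\phi$ for $\lambda\phi$. Constants in $\lesssim$ are absolute once $K$ is large. The quantities $o(\cdot)$, $O(\cdot)$ and $C_K$ may depend on $\delta$ and on the original $\phi$ and $b$, but not on $\lambda$.

By \eqref{boot}, $\|bu\|_q^q\lesssim K$, and so $\|u\|_q=O(K^{p/q})$. The left sides of \eqref{boot} are continuous functions of $u\in L^q$. Hence, for one sufficiently large $K$, Lemma \ref{local}(b) shows that the set of admissible $\lambda_0$ is open and closed in $[0,1]$. It contains $0$, so the proposition will follow.

\emph{Step 2. Splitting the solution.} Define $w$ by
\begin{equation}\label{w}
w=Q\phi-QRG,\qquad G=f(bu)-f(bu-bw).
\end{equation}
By \eqref{basic} and \eqref{SN}, the right side is a contraction on the ball $\|w\|_{\cS}\le\delta$. The solution depends continuously on $\lambda$, and
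\begin{equation}\label{wsmall}
\|w\|_{\cS}+\|G\|_{\cN}\lesssim\|Q\phi\|_{\cH}=o(1).
\end{equation}
Put $v=u-w$. Then
\[
v=l+h,\qquad l=P_{\le4}u,\qquad h=-QRf(bv),\qquad \|bv\|_X\le2\delta .
\]
For $M\ge1$, the commutator $[b,P_{\le M}]$ has norm $O(K^{-1})$ on $L^q$, while $u$ and $v$ have norm $o(K)$. Therefore
\begin{equation}\label{comm}
\|bl\|_X+\|bP_{\le M}v\|_X\lesssim\delta .
\end{equation}

We need a crude bound on the high frequencies of $v$. For $M\ge8$ we have $P_{>M}v=-RP_{>M}f(bv)$, which is bounded in $\cS$ by $C_K$. Let $M'=M/(2q)\ge8$. The function $P_{\le M'}(b^p)\,(P_{\le M'}v)^p$ is annihilated by $P_{>M}$. Since $b$ is smooth in $s$, it follows that
\[
\|P_{>M}f(bP_{\le M'}v)\|_{q'}\le C_KM^{-2}.
\]
We estimate $f(bv)-f(bP_{\le M'}v)$ by \eqref{basic} and \eqref{comm}, and obtain
\[
\|P_{>M}v\|_{\cS}\le C\delta^{p-1}\|P_{>M/(2q)}v\|_{\cS}+C_KM^{-2}.
\]
For small $\delta$, iteration gives $\|P_{>M}v\|_q\le C_KM^{-2}$.

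\emph{Step 3. Exponential decay of $v$ in frequency.} Set
\[
e_j=e^{\min(|j|,\Lambda)},\qquad \|g\|_{\cA}=\sum_je_j\|\Pi_jg\|_{X_-}.
\]
By Step 2, $\|h\|_{\cA}$ is finite and continuous in $\lambda$. It vanishes at $\lambda=0$.

The weights satisfy $e_{i+j}\le e_ie_j$ and $e_j\lesssim K^{20}$. For $|j|\ge2$ and every $m$ we have $\|\Pi_jb\|_\infty=O((|j|K)^{-m})$. Consequently $\|bh\|_{\cA}\lesssim\|h\|_{\cA}$. Also $\|bl\|_{\cA}\lesssim\delta$: for $|j|\le20$ use \eqref{comm}, and for $|j|>20$ only the rapidly decaying pieces of $b$ contribute. Expanding $(bv)^p$ into frequency bands and using H\"older's inequality on each half slab, we get
\begin{equation}\label{alg}
\sum_je_j\|\Pi_jf(bv)\|_{Y_-}\lesssim(\delta+\|h\|_{\cA})^p .
\end{equation}

We apply Lemma \ref{logS} to $F=\Pi_jf(bv)$ for $|j|\ge4$; for other $j$ we have $\Pi_jh=0$. Clearly $\|F\|_Y\lesssim1$. We claim that
\begin{equation}\label{Ej}
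\cE\lesssim|j|^{1/2}e^{|j|}.
\end{equation}
If $|j|\ge N$, then \eqref{str} gives $\cE\lesssim|j|^{1/2}\|f(bv)\|_{q'}\lesssim|j|^{1/2}K$, and $K\le e^{|j|}$. If $|j|<N$, write $F=\Pi_jP_{\le N}f(bu)-\Pi_jG$. Since $\Pi_j$ is an average of translations in $s$, and translates of past sets are past sets, the first term contributes $\lesssim1$ by \eqref{boot}. The second contributes $\lesssim|j|^{1/2}$ by \eqref{SN} and \eqref{wsmall}. This proves \eqref{Ej}.

Choose $L=e^{|j|/\delta}$. Since $\theta\ge\frac12$,
\[
|j|^{-\theta}(\log L)^{1-\theta}\le\delta^{-1}|j|^{1-2\theta}\le\delta^{-1}.
\]
Summing Lemma \ref{logS} against $e_j$ gives
\[
\|h\|_{\cA}\lesssim\delta^{-1}(\delta+\|h\|_{\cA})^p+\sum_{|j|\ge4}|j|^{C+1}e^{2|j|-c|j|/\delta}.
\]
As $p\ge3$, the right side is $\lesssim\delta^2$ whenever $\|h\|_{\cA}\le2\delta$. By continuity in $\lambda$, we conclude that $\|h\|_{\cA}\le\delta$.

Now \eqref{alg} gives $\|P_{>\Lambda}f(bv)\|_{Y_-}\lesssim e^{-\Lambda}\le K^{-20}$. So the $L^{q'}$ norm of $P_{>\Lambda}f(bv)$ on $|s|\le2K$ is $O(K^{-19})$. The same bound holds on $|s|>2K$, by the support of $b$ and the decay of the kernel of $P_{\le\Lambda}$. Put
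\[
v_0=P_{\le\Lambda}v,\qquad b_0=P_{\le1}b,\qquad U=b_0v_0 .
\]
By \eqref{str}, we have proved that
\begin{equation}\label{negl}
\|v-v_0\|_q+\|bv-U\|_q+\|b-b_0\|_\infty=O(K^{-10}),\qquad \|U\|_X\lesssim\delta .
\end{equation}

\emph{Step 4. The moderate frequencies of $w$.} Let $H$ be a dyadic number comparable to $\Lambda^{50}$. For dyadic $M\ge H$, set
\[
\kappa(M)=\|P_{\le M}Q\phi\|_{\cH}+\|P_{\le M}G\|_{\cN}.
\]
This function is bounded, and $\|P_{\le M}w\|_{\cS}\lesssim\kappa(M)$. We claim that
\begin{equation}\label{kappa}
\kappa(H)=o(\Lambda^{-1/2}).
\end{equation}

We estimate $P_{\le M}G$ by duality. It suffices to bound $\int|gG|$, where $\|g\|_{\cS}\lesssim1$ and $g$ has spectrum in $[-2M,2M]$. Up to an error which is $O(K^{-10})$ in $L^{q'}$,
\[
|G|\lesssim(|U|^{p-1}+|w|^{p-1})|w| .
\]
In the last factor write $w=P_{\le M}w+\sum_{M'>M}w_{M'}$, where $w_{M'}=(P_{\le M'}-P_{\le M'/2})w$. The first piece contributes $\lesssim\delta^{p-1}\kappa(M)$, by \eqref{basic}.

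Put $\kappa'=\kappa(M')+\kappa(M'/2)$. Since $w_{M'}=P_{>M'/4}w_{M'}$, the estimate \eqref{gain} applies to $w_{M'}$, with last factor $\lesssim\kappa'^2$. Using it with the weights $U$ and $g$, and the Cauchy--Schwarz inequality, we get
\begin{gather*}
\int|g||U|^{p-1}|w_{M'}|\lesssim\delta^{p-1}(M/M')^{\theta/2}\kappa',\\
\int|gw_{M'}|^{q/2}\le\Big(\int|g|^{p-1}|w_{M'}|^2\Big)^{1/2}\Big(\int|g|^2|w_{M'}|^{p-1}\Big)^{1/2}\lesssim(M/M')^{\theta/2}\kappa'^{\,q/2}.
\end{gather*}
Also $\int|g||w|^{p-1}|w_{M'}|\le\|w\|_q^{p-1}\|gw_{M'}\|_{q/2}$. Thus, with $\nu=\theta/q\ge\frac19$,
\[
\kappa(M)\le\|P_{\le M}Q\phi\|_{\cH}+C\delta^{p-1}\sum_{M'\ge M}(M/M')^\nu\kappa(M')+O(K^{-10}).
\]
Multiply by $(H/M)^{\nu/2}$ and take the supremum over $M\ge H$. The sum is absorbed, leaving
\[
\kappa(H)\lesssim\sup_{M\ge H}(H/M)^{\nu/2}\|P_{\le M}Q\phi\|_{\cH}+O(K^{-10}).
\]
For $M\le\Lambda^{99}$ use \eqref{data}. For $M>\Lambda^{99}$ use $(H/M)^{\nu/2}\lesssim\Lambda^{-2}$. This proves \eqref{kappa}.

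Set $w_0=P_{\le N}w$, $w_1=P_{\le H}w$ and $w_2=P_{>H}w$. Then
\begin{equation}\label{w01}
\|w_0\|_{\cS}+\|w_1\|_{\cS}+\|P_{\le N}G\|_{\cN}=o(\Lambda^{-1/2}).
\end{equation}

\emph{Step 5. Almost conservation.} Let $\bar u=P_{\le N}u$, and let $\chi=\chi_D$ for any past set $D$. Apply Lemma \ref{energy} to $\bar u$, and integrate $\chi b^p\bar u^p\partial_s\bar u$ by parts in $s$. This gives
\begin{multline}\label{ac}
\cP\big(P_{\le N}\phi-E(\chi P_{\le N}f(bu))\big)^2+\frac2q\int|\partial_s\chi|\,b^p\bar u^q\\
\le\cP(P_{\le N}\phi)^2+\frac2q\int\chi\,\partial_s(b^p)\,\bar u^q-2I,
\end{multline}
where
\[
I=\int\chi\,\partial_s\bar u\,\big[P_{\le N}f(bu)-f(b\bar u)\big].
\]
The first term on the right is $o(1)$ by \eqref{data}. By \eqref{wsmall} and \eqref{negl}, $\|u-\bar u\|_q=o(1)$. By Lemma \ref{local}(a), $\|u\|_{L^q(D_0)}=O(1)$. Since $\partial_sb\le0$ off $D_0$, the second term is bounded above by $O(K^{-1})$.

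It remains to show that $I=o(1)$. By \eqref{negl}, replacing $b$ by $b_0$ and $v$ by $v_0$ anywhere in $I$ costs $O(NK^{p-10})=o(1)$. Since $P_{\le N}f(U)=f(U)$, we obtain
\[
I=\int\chi\,(\partial_sw_0+\partial_sv_0)\,\mathcal G+o(1),\qquad \mathcal G=P_{\le N}G-f(U+b_0w_0)+f(U).
\]
By \eqref{basic} and \eqref{w01}, $\|\mathcal G\|_{\cN}=o(\Lambda^{-1/2})$. By Bernstein's inequality, $\|\partial_sw_0\|_{\cS}=o(\Lambda^{1/2})$. So the term with $\partial_sw_0$ is $o(1)$.

In the other term we may drop $P_{\le N}$, because $\chi\partial_sv_0$ has spectrum in $[-N,N]$. Up to $o(1)$, this term equals
\[
\int\chi\,\partial_sv_0\,\big[(U+b_0w)^p-(U+b_0w_0)^p\big].
\]
The part which is linear in $w$ and $w_0$ is $p\int\chi b_0U^{p-1}\partial_sv_0\,P_{>N}w$. It vanishes, because $\chi b_0U^{p-1}\partial_sv_0$ also has spectrum in $[-N,N]$.

Let $Z=|U|+\Lambda^{-1}|b_0\partial_sv_0|$. Since $b_0\partial_sv_0=\partial_sU-v_0\partial_sb_0$, we have $\|Z\|_X\lesssim\delta$. The remaining parts are bounded by a constant times
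\[
\Lambda\sum_{i=0}^2\int\big(Z^{p-1}w_i^2+Z|w_i|^p\big).
\]
By H\"older's inequality,
\[
\int Z|w_i|^p\le\Big(\int Z^{p-1}w_i^2\Big)^{\frac1{p-1}}\Big(\int|w_i|^q\Big)^{\frac{p-2}{p-1}}.
\]
For $i=0,1$ the integrals are $o(\Lambda^{-1})$ by \eqref{w01}. For $i=2$, both functions in the definition of $Z$ have spectrum in $[-3\Lambda,3\Lambda]$, so \eqref{gain} gives $\int Z^{p-1}w_2^2\lesssim(\Lambda/H)^\theta\lesssim\Lambda^{-24}$. Hence $I=o(1)$.

We have shown that the left side of \eqref{ac} is $o(1)$, uniformly in $D$. With \eqref{data}, this makes the second quantity in \eqref{boot} $o(1)$. If $D$ is a solid backward cone, or the complement of a solid forward cone, then $|\partial_s\chi_D|\gtrsim1$ on the corresponding half slab. Since $b^q\le b^p$, we get $\|b\bar u\|_X=o(1)$, and hence $\|bu\|_X=o(1)$.
\end{proof}

\begin{proposition}\label{ex23}
In case (i) of Theorem \ref{t3}, a solution in $L^q(\R^{1+d})$ exists.
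\end{proposition}
\begin{proof}
Write $(\phi,\Omega)$ for the equation $u+R(1_\Omega f(u))=\phi$. We first solve it on $\{s<0\}$. By Lemma \ref{local}(a) it has a solution on $\{s<-s_0\}$ for large $s_0$. After restarting, we may assume that $\Omega\subset\{s>-s_0\}$.

Let $\Omega_\tau$ be $\Omega$ translated by $\tau>0$ in $s$, and let $Z=\Omega\setminus\Omega_\tau$. Choose $\tau$ so small that $\|\phi\|_{L^q(Z)}\ll\epsilon_0$. There is a solution on $\Omega_\tau^c$. Restarting gives a problem $(\psi,\Omega_\tau)$ with $\|\psi\|_{L^q(Z)}\ll\epsilon_0$.

Let $b_1$ be the convolution in $s$ of $1_\Omega$ with a smooth probability density supported in $(0,\tau)$. Then $b_1=1$ on $\Omega_\tau$ and $b_1=0$ off $\Omega$. By contraction in $L^q(Z)$, solve
\[
u'=\psi-R^*F',\qquad F'=1_Zf(b_1u'),
\]
and put $\phi'=\psi+EF'$. Then $u'=\phi'-RF'$. So $u'$ solves $u'+Rf(b_1u')=\phi'$ on $\Omega_\tau^c$, and restarting this equation again gives $(\psi,\Omega_\tau)$.

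Now apply Proposition \ref{main} to $\phi'$, with $D_0=\Omega_\tau^c$ and $b=b_1\beta(s)$. Here $\beta$ is smooth and nonincreasing, with $\beta=1$ for $s\le0$ and $\beta=0$ for $s\ge1$. The result solves $(\psi,\Omega_\tau)$, and hence $(\phi,\Omega)$, on $\{s<0\}$. Reflecting in $x_d$, we see that every problem $(\phi,\Omega)$ can also be solved on $\{\sigma<0\}$.

To obtain a global solution, restart and translate so that $\Omega\subset\{\sigma>0\}$. The transformation \eqref{lens} maps $\{\sigma>0\}$ onto $\{\tilde\sigma<0\}$. It turns $(\phi,\Omega)$ into the restriction to $\{\tilde\sigma<0\}$ of a problem of the same kind, which we have just solved. Transforming back completes the proof.
\end{proof}

\section{Scattering when $d\ge4$}
Every radial $\Phi\in L^q$ admits a decomposition as in the next proposition, which therefore gives existence in case (ii) of Theorem \ref{t3}.

\begin{proposition}\label{rad}
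Let $d\ge4$. There is $\epsilon=\epsilon(d)>0$ with the following property. If $\Phi=\Phi_0+\Phi_1$ with both parts radial, $|\Phi_0|\le B1_{|t|+|x|\le B}$ and $\|\Phi_1\|_q\le\epsilon$, then $u+Rf(u)=\Phi$ has a solution with $\|u\|_q\le C(d,B)$.
\end{proposition}
\begin{proof}
Translate in time so that $\Phi_0$ is supported in $t\ge|x|+1$. There is a small solution on the complement of $C^+$. After restarting, which changes $\Phi_1$ by $O(\epsilon^p)$, we may assume that $\Phi$ is supported in $C^+$.

The conformal inversion
\[
u(t,x)\longmapsto(t^2-|x|^2)^{-\frac{d-1}2}\,u\Big(\frac{(-t,x)}{t^2-|x|^2}\Big)
\]
is an isometry from $L^q(C^+)$ to $L^q(C^-)$. It preserves the equation, the causal order and radial symmetry. The new $\Phi_0$ is bounded in terms of $B$ and is supported in $t\ge-1$. Restart at $t=-1$. It now suffices to solve on $\{t<0\}$, with $\Phi$ supported in $\{-1\le t\le-|x|\}$, $|\Phi_0|\le C(B)$ and $\|\Phi_1\|_q\lesssim\epsilon$.

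By Lemma \ref{local}, we only need to bound the norm of a solution on $\{t<T\}$, uniformly in $T\le0$. All functions below are radial and supported in $-1\le t<T$, $r=|x|\le2$.

Choose $A$ with $\|u1_{|u|>A}\|_q\le\epsilon$. Write $[u]_a=\max(-a,\min(u,a))$, and define $w$ by
\[
w=\Phi_1-Rf([u]_{2\alpha}),\qquad \alpha=|w|+|u|1_{|u|>A}.
\]
This is a contraction in $L^q$, and $\|\alpha\|_q\lesssim\epsilon$. Put $v=u-w-\Phi_0$. Then $v=-R(f(u)-f([u]_{2\alpha}))$. The source vanishes where $|u|>A$. It is therefore bounded, and $v$ has finite energy.

Write $\Box v+f(v)=e$. Where $|u|\le2\alpha$, we have $e=f(v)$ and $|v|\le3\alpha+|\Phi_0|$. Elsewhere $\alpha\le|v|+|\Phi_0|$ and $|e|\le|f(u)-f(v)|+(2\alpha)^p$. In both cases,
\begin{equation}\label{err}
|e|\lesssim|v|^{p-1}\min(|v|,\alpha)+|\Phi_0|(|v|+|\Phi_0|)^{p-1}.
\end{equation}

Let $g=|\nabla_{t,x}v|+|v|/r$, and set
\[
\cE=\sup_t\int(g^2+|v|^q)\,dx+\iint\Big(\frac{v^2}{r^3}+\frac{|v|^q}r\Big)dx\,dt+\sup_{\mu>0}\frac1\mu\iint_{r\le\mu}g^2\,dx\,dt .
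\]
The energy, Morawetz and local energy estimates (compare \cite[Section 3]{D3}) give
\begin{equation}\label{mor}
\cE\lesssim\iint g\,|e|\,dx\,dt .
\end{equation}
Indeed, $V=r^{(d-1)/2}v$ satisfies
\[
V_{tt}-V_{rr}+r^{-2}\Big(\frac{(d-1)(d-3)}4V+f(V)\Big)=r^{\frac{d-1}2}e .
\]
Multiply in turn by $V_t$, $V_r$ and $\frac r{r+\mu}V_r$, integrate, and use Hardy's inequality. The resulting bulk terms are nonnegative, and there is no boundary term at $r=0$ since $d\ge4$.

Integrating $\partial_r|v|^{1+q/2}$ from $r$ to infinity gives $|v|^{1+q/2}\lesssim r^{1-d}\sup_t\int(g^2+|v|^q)\,dx$. In particular,
\begin{equation}\label{sob}
|v|^{p-1}\lesssim r^{-2}(r\cE)^{2/d}.
\end{equation}
The same pointwise bound and the linear versions of \eqref{mor} show that $\cE<\infty$. They also justify \eqref{mor}, by smoothing the bounded source.

On the region $r\simeq\mu$ we have $\|g\|_2^2+\|v\|_q^q\lesssim\mu\cE$ and $\|v\|_2^2\lesssim\mu^3\cE$. Together with \eqref{sob}, this gives two bounds on that region:
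\begin{align*}
\iint g|v|^p&\le\|g\|_2\|v\|_2\|v\|_\infty^{p-1}\lesssim\cE\,(\mu\cE)^{2/d},\\
\iint g|v|^{p-1}\alpha&\le\|g\|_2\|v\|_q^{\frac{p-1}2}\|v\|_\infty^{\frac{p-1}2}\|\alpha\|_q\lesssim\epsilon\,\cE\,(\mu\cE)^{-\gamma},
\end{align*}
where $\gamma=\frac12-\frac1{d+1}-\frac1d\ge\frac1{20}$. Summing the smaller of the two bounds over dyadic $\mu$, we see that the first term in \eqref{err} contributes $\lesssim\epsilon^c\cE$ to \eqref{mor}, for some $c=c(d)>0$.

Since $2(p-1)\le q$, the second term contributes at most $C(B)\cE^{1/2}(1+\cE^\theta)$. As $\theta<\frac12$, we conclude for small $\epsilon$ that $\cE\le C(d,B)$. Finally $\|v\|_q^q\le\cE$, which bounds $u=v+w+\Phi_0$.
\end{proof}

\section{Profile decomposition}
It remains to prove the uniform bounds in Theorem \ref{t3}. We use induction on the norm, in the manner of \cite{BG}, and the following consequence of the profile decomposition of Ramos \cite{Ra}. Its radial form is stated in \cite[Section 7]{D3}.

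\begin{theorem}[\cite{Ra}]\label{ramos}
Let $d\ge2$, and let $\phi_n$ be bounded in $\cH$. Suppose that $g_n\phi_n\rightharpoonup0$ for every sequence $g_n$ in the group generated by translations, scalings and orthochronous Lorentz transformations. Then $\|\phi_n\|_q\to0$. If the $\phi_n$ are radial, it suffices to consider scalings and time translations.
\end{theorem}

Call a bounded sequence in $L^q$ \emph{vanishing} if it tends to zero locally in measure. Call a sequence in $L^r$ \emph{tame} if, for each $\epsilon>0$, it is the sum of a uniformly bounded sequence with a common compact support and a sequence with norms at most $\epsilon$. A tame vanishing sequence tends to zero in $L^q$.

We use the Kadec--Pe\l czy\'nski splitting: along a subsequence, any bounded sequence $\Phi_n$ in $L^q$ is the sum of a tame sequence and a vanishing sequence with disjoint supports. The tame part is the restriction of $\Phi_n$ to $\{|\Phi_n|+|t|+|x|\le m_n\}$, with $m_n\to\infty$ slowly enough.

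\begin{lemma}\label{dec}
Let $\Phi_n'$ be tame and $\Phi_n''$ vanishing. Suppose that the corresponding solutions $u_n'$ and $u_n''$ of $u+Rf(u)=\Phi$ are bounded in $L^q$. Then, along a subsequence, the solutions for $\Phi_n'+\Phi_n''$ are bounded in $L^q$.
\end{lemma}
\begin{proof}
By Section 2 and Rellich's theorem, $R$ and $R^*$ are compact from $L^{q'}$ to $L^1_{\rm loc}$. By duality, $R$ maps tame sequences in $L^{q'}$ to precompact, and hence tame, sequences in $L^q$.

Along a subsequence, $u_n''$ converges almost everywhere. The limit solves $u+Rf(u)=0$, so it is zero. Thus $u_n''$ is vanishing.

Next split $u_n'=\alpha_n+\beta_n$ into tame and vanishing parts with disjoint supports. Then
\[
\beta_n+Rf(\beta_n)=\Phi_n'-\alpha_n-Rf(\alpha_n).
\]
The left side is vanishing and the right side is tame, so both tend to zero in $L^q$. By Lemma \ref{local}(a), $\beta_n\to0$. Hence $u_n'$ is tame.

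It follows that
\[
|f(u_n'+u_n'')-f(u_n')-f(u_n'')|\lesssim|u_n'|^{p-1}|u_n''|+|u_n'||u_n''|^{p-1}
\]
tends to zero in $L^{q'}$. Now apply Lemma \ref{local}(b) to the approximate solution $u_n'+u_n''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Existence was proved in Propositions \ref{ex23} and \ref{rad}. Let $A_*$ be the supremum of those $A$ for which the solutions are uniformly bounded when $\|\phi\|_{\cH}\le A$ in case (i), or when $\|\Phi\|_q\le A$ in case (ii). By Lemma \ref{local}, $A_*>0$. Suppose that $A_*<\infty$. Then there are data whose norms have upper limit at most $A_*$, and whose solutions satisfy $\|u_n\|_q\to\infty$. We pass to subsequences freely.

\emph{Case (i).} The data are $1_{\Omega_n}\phi_n$, and $\|\phi_n\|_q\not\to0$. The symmetries in Theorem \ref{ramos} preserve the equation, the norms and the class of future sets. So we may assume that $\phi_n=\phi+r_n$, with $\phi\ne0$ and $r_n\rightharpoonup0$. Then $\limsup\|r_n\|_{\cH}<A_*$, so the solutions for $1_{\Omega_n}r_n$ are bounded. This sequence is vanishing, by Rellich's theorem.

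By the Arzel\`a--Ascoli theorem, $1_{\Omega_n}\to1_\Omega$ almost everywhere for some future set $\Omega$. Thus $1_{\Omega_n}\phi\to1_\Omega\phi$ in $L^q$. This sequence is tame, and its solutions are bounded by Proposition \ref{ex23} and Lemma \ref{local}(b). Lemma \ref{dec} now contradicts $\|u_n\|_q\to\infty$.

\emph{Case (ii).} Suppose first that $g_n\Phi_n$ is vanishing for every sequence $g_n$ of scalings and time translations. Let $F_n=f(\Phi_n)$. For any time intervals $I_n$ we then have $g_nE(1_{I_n}F_n)\rightharpoonup0$, and so $\|E(1_{I_n}F_n)\|_q\to0$ by Theorem \ref{ramos}.

As in \cite{CK}, divide $\R$ into $J$ intervals $I_n^i$ carrying equal parts of $\int|F_n|^{q'}$. Then
\[
RF_n=\sum_i1_{t>\sup I_n^i}\,E(1_{I_n^i}F_n)+\sum_i1_{I_n^i}\,R(1_{I_n^i}F_n).
\]
The first sum tends to zero in $L^q$, and the second has norm $O(J^{1/q-1/q'})$. Since $J$ is arbitrary, $RF_n\to0$. So $\Phi_n$ is itself an approximate solution, and Lemma \ref{local}(b) bounds $u_n$, a contradiction.

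We may therefore apply symmetries so that no subsequence of $\Phi_n$ is vanishing. Split $\Phi_n=\Phi_n'+\Phi_n''$ into radial tame and vanishing parts with disjoint supports. Then $\liminf\|\Phi_n'\|_q>0$, and so $\limsup\|\Phi_n''\|_q<A_*$. The solutions for $\Phi_n''$ are bounded by the definition of $A_*$, and those for $\Phi_n'$ are bounded by Proposition \ref{rad}. Lemma \ref{dec} again gives a contradiction.

Hence $A_*=\infty$ in both cases. This proves Theorem \ref{t3}, and with it Theorems \ref{t1} and \ref{t2}.
\end{proof}

\end{document}
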